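\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sS}{\mathcal{S}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\wS}{\widetilde{\mathbf{S}}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\del}{\partial}
\newcommand{\wh}{\widehat}

\title[Periodicity for fibre bundles]{Periodicity in topological surgery and the realisation of block structures by fibre bundles}
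\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact oriented topological manifold of dimension at least $9$, with any fundamental group. An element of the structure group $\sS_\del(M\times D^k)$ is a block bundle over $S^k$. We show that, for every $k\geq 3$, the obstruction to representing it by a fibre bundle is divisible by every odd integer. No stable range is assumed.

As an application we show that, up to a power of $2$, all Wall realisations coming from finite subgroups of $\pi_1(M)$ are represented by smooth bundles over spheres when $M$ is smooth. Hence the $\rho$-invariant detects rational homotopy groups of $B\Diff(M)$ and $B\Top(M)$ in arbitrarily high degrees.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a compact connected oriented topological manifold of dimension $d\geq 5$ and let $\pi=\pi_1(M)$. A \emph{structure} on $M$ is a simple homotopy equivalence $M'\to M$ of compact manifolds which is a homeomorphism on the boundary. Fibre bundles with a structure on each fibre are classified by the structure space $\bS(M)$, and the corresponding block bundles by the block structure space $\wS(M)$. There is a homotopy fibre sequence
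\[
\widetilde{\Top}(M)/\Top(M)\longrightarrow \bS(M)\longrightarrow \wS(M),
\]
where $\Top(M)$ and $\widetilde\Top(M)$ are the groups of homeomorphisms and of block homeomorphisms fixing the boundary.

It is $\bS(M)$ that governs the homeomorphism group, but it is $\wS(M)$ that surgery computes. For $k\geq1$ we have $\pi_k\wS(M)=\sS_\del(M\times D^k)$, and these groups are $4$-periodic by Siebenmann periodicity. An element $x\in\sS_\del(M\times D^k)$ is represented by a fibre bundle over $S^k$ exactly when the obstruction
\[
\del x\in\pi_{k-1}\big(\widetilde{\Top}(M)/\Top(M)\big)
\]
vanishes. Burghelea and Lashof \cite{BL} showed that it vanishes away from $2$ when $k$ lies in the concordance stable range, for which Igusa's estimate is about $d/3$ \cite{Ig}. For a given $M$ this covers finitely many of the periodic groups. Our main theorem concerns all of them.

Let $P_k=S^{k-1}\cup_m D^k$ be the mod $m$ Moore space and let $q\colon P_k\to S^k$ be the collapse map.

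\begin{thm}\label{thm:main}
Let $M$ be a compact connected oriented topological manifold of dimension $d\geq9$, let $k\geq3$ and let $x\in\sS_\del(M\times D^k)$. Then $\del x$ is divisible by every odd integer. Equivalently, for every odd $m$ the map $x\circ q\colon P_k\to\wS(M)$ lifts to $\bS(M)$.
\end{thm}

In a finitely generated abelian group such an element has $2$-power order. So the finiteness theorem of Bustamante, Krannich and Kupers \cite{BKK} gives

\begin{cor}\label{cor:finite}
If $M$ is a closed oriented smooth manifold of even dimension $d\geq10$ with finite fundamental group, then
\[
\pi_k\bS(M)[\tfrac12]\longrightarrow\sS_\del(M\times D^k)[\tfrac12]
\]
is surjective for every $k\geq3$.
\end{cor}

The smooth analogue of Corollary \ref{cor:finite} is false, since the vertical tangent bundle of a smooth bundle has $p_i=0$ for $2i>d$. It does hold for the part of the structure group which comes from Wall realisation $\omega\colon L_{d+k+1}(\Z\pi)\to\sS_\del(M\times D^k)$. All $L$-groups carry the decoration $s$.

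\begin{thm}\label{thm:smooth}
Let $M$ be a compact connected oriented smooth manifold of dimension $d\geq8$ and let $\varphi\colon H\to\pi$ be a homomorphism from a finite group. Let $k\geq1$ with $d+k=2l-1$ and let $a\in L_{2l}(\Z H)$. Then $2^i\omega(\varphi_*a)$ is represented by a smooth fibre bundle over $S^k$ for some $i\geq0$.
\end{thm}

Recall that a closed oriented $(2l-1)$-manifold with finite fundamental group $G$ has a $\rho$-invariant in $\Q R_{\wh G}^{(-1)^l}$. This is the $(-1)^l$-eigenspace of conjugation on $\Q\otimes R(G)$, taken modulo the regular representation; see \cite[Section 2]{CM}.

\begin{cor}\label{cor:rho}
Let $M$ be a closed connected oriented smooth manifold of dimension $d\geq8$, and let $k\geq2$ with $d+k=2l-1$.
\begin{enumerate}
\item If $G=\pi$ is finite, then the $\rho$-invariants of the total spaces of fibre homotopically trivial smooth $M$-bundles over $S^k$ span $\Q R_{\wh G}^{(-1)^l}$. The rank of the image of $\pi_kB\Diff(M)\to\pi_kB\Top(M)$ is at least the dimension of this space.
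\item If $\pi$ is not torsion free and $l$ is even, then this image contains an element of infinite order.
\end{enumerate}
\end{cor}

\subsection{The outline of the proof of Theorem \ref{thm:main}}

Algebraically, periodicity is multiplication by the generator $t$ of $L^4(\Z)$. The Cappell--Weinberger map \cite{CW} realises it geometrically at the price of raising the dimension of the manifolds. Crowley and Macko proved this for $8$-fold periodicity, and showed that the map preserves the $\rho$-invariant \cite{CM}. We need to multiply by $t^r$ while the dimension of the manifolds stays fixed.

Let $C\subset S^1\subset S^3$ be cyclic of odd order $m$. The Moore space $P=P_2$ is the $2$-skeleton of the lens space $S^3/C$. A skew-hermitian form $E$ over $\Z C$ gives a local system of forms on $P$. For a suitable $E$ its class in $L$-cohomology is a unit multiple of $q^*t$ (Proposition \ref{prop:sign}). So we tensor a surgery problem with $E^{\otimes r}$, realise the result by a structure with a free action of $G=C^r$, and form the associated flat bundle over $P^{\times r}$.

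The difficulty is that $G$ does not act on $M$. Indeed no compact manifold admits effective actions of $C^r$ for all $r$. The following substitute says that $G$ acts freely on a codimension $0$ piece of $M$, and that the associated flat bundle embeds in the trivial bundle. The term $(\delta,1)$-connected is recalled in Section \ref{sec:control}.

\begin{prop}\label{prop:flat}
Let $N$ be a compact connected oriented smooth $4$-manifold and let $U=N\times D^{e-4}$ with $e\geq8$. Let $r\geq0$, $G=C^r$ and $\delta>0$. Then there are a compact connected oriented smooth $e$-manifold $Q$, a $G$-covering $\wh Q\to Q$, a map $p\colon Q\to N$ and a smooth family of orientation preserving embeddings
\[
\iota_g\colon\wh Q\longrightarrow\operatorname{int}U,\qquad g\in(S^3)^r,
\]
with the following properties, where $\wh p\colon\wh Q\to Q\to N$ is the composite:
\begin{enumerate}
\item $\iota_{gc}=\iota_g\circ c$ for all $c\in G$;
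\item $\wh p$ is $(\delta,1)$-connected;
\item $\pr_N\circ\iota_g$ is $\delta$-close to $\wh p$ for all $g$.
\end{enumerate}
\end{prop}

We take $U$ to be a neighbourhood of a $2$-skeleton of $M$. This suffices for elements in the image of $\omega$. An element with non-trivial normal invariant need not come from $U$, and for these we take the $2$-skeleton very fine. We then construct, over each point of $P^{\times r}$, a path of structures from the identity to a structure which is controlled over $M$. The $\alpha$-approximation theorem closes these paths up to loops in $\bS(M)$.

\subsection{Block bundles and fibre bundles}

In the stable range the relation between $\bS(M)$ and $\wS(M)$ is described by the work of Burghelea and Lashof \cite{BL} and of Weiss and Williams \cite{WW1,WW2}. The latter shows that there are genuine obstructions at the prime $2$.

Outside that range, work has centred on Pontryagin classes of Euclidean bundles. Weiss discovered that they need not vanish above the classical range \cite{We}. Galatius and Randal-Williams proved that they are algebraically independent \cite{GRW}. Krannich and Kupers obtained a rational decomposition of the homeomorphism spaces of a class of manifolds, and deduced that $B\Top(d)\to B\Top$ is onto on rational homotopy groups for $d\geq6$ \cite{KK}. The proofs in \cite{We} and \cite{KK} use embedding calculus. The proof of Theorem \ref{thm:main} uses neither embedding calculus nor concordance stability.

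Two of its ingredients are borrowed. The idea of using cyclic group actions with prescribed $G$-signature, and then finite generation to pass to characteristic zero, is due to Galatius and Randal-Williams. They use a single action on a sphere, and remark that homotopy groups do not seem accessible in this way \cite{GRW}. Proposition \ref{prop:flat} is what gives access to them. Controlled Wall realisation near a fine $2$-skeleton is the basic step in the construction of exotic homology manifolds by Bryant, Ferry, Mio and Weinberger \cite{BFMW}. We also note that the analogue of Corollary \ref{cor:rho}(2) for $k=1$ was pointed out by Chang and Weinberger \cite{ChW}.

\begin{rem}
For general $M$ we do not know whether $\pi_{k-1}(\widetilde\Top(M)/\Top(M))[\frac12]$ can contain non-zero infinitely divisible elements. Hence we do not claim that $\del x$ always has $2$-power order.
\end{rem}

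The paper is arranged as follows. Sections \ref{sec:control} and \ref{sec:algebra} set up controlled structures and their algebraic invariants. In Section \ref{sec:flat} we prove Proposition \ref{prop:flat} and compute the invariants of the resulting families. Section \ref{sec:moore} contains the facts we need about Moore spaces. The proofs of the results above are completed in Section \ref{sec:completion}.

\section{Controlled structures}\label{sec:control}

Fix a metric on $M$. A map $f\colon Y\to X$ to a metric space is \emph{$(\delta,1)$-connected} if it has the following lifting property \cite{Qu}. Given a relative $2$-complex $(R,R_0)$, a map $u\colon R\to X$ and a lift of $u|_{R_0}$ to $Y$, the lift extends to a map $R\to Y$ whose composite with $f$ is $\delta$-close to $u$. If $X$ is a compact manifold and $\delta$ is small, such a map is an isomorphism on $\pi_0$ and $\pi_1$. Up to a change of $\delta$, the property is preserved by small perturbations, by composition, and by pulling back along finite coverings.

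To avoid keeping track of estimates we work with sequences. A \emph{sequence of $e$-manifolds over $M$} is a sequence $X=(X_j)_{j\geq1}$ of compact oriented $e$-manifolds with control maps $X_j\to M$. Sequences which agree for large $j$ are identified. Sizes are measured in $M$, and \emph{small} means of size tending to $0$ as $j\to\infty$. A sequence of maps to $M$ is \emph{finely $1$-connected} if it is $(\delta_j,1)$-connected with $\delta_j\to0$. We regard $M$ as a constant sequence, with the identity as control map.

The $n$-simplices of $\bS(X_j)$ are the fibre bundles over $\Delta^n$ with a fibrewise structure on $X_j$. Put
\[
\bS_\infty(X)=\operatorname*{colim}_n\prod_{j\geq n}\bS(X_j).
\]
Let $\bS^c_\infty(X)\subset\bS_\infty(X)$ consist of the sequences of families which are small homotopy equivalences rel boundary, uniformly in the parameter.

\begin{defn}
Let $F(X)$ be the homotopy fibre of $\bS^c_\infty(X)\to\bS_\infty(X)$ over the identity.
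\end{defn}

Thus a map from a finite complex $B$ to $F(X)$ is a sequence of families of structures over $B\times I$, trivial over $B\times0$ and small over $B\times1$. We use three operations.

\begin{itemize}
\item[(a)] \emph{Extension by the identity.} If $X\subset X'$ has codimension $0$ and the control maps agree up to a small error, there is a map $F(X)\to F(X')$.
\item[(b)] \emph{Stacking.} If $X_j=N_j\times D^n$ with $n\geq2$ and the control maps factor through $N_j$, then $F(X)$ is a homotopy associative and homotopy commutative $H$-space.
\item[(c)] \emph{Absorbing a circle.} Taking total spaces over $S^1$ turns a map $S^1\times B\to F(X)$ into a map $B\to F(X\times S^1)$.
\end{itemize}

\begin{lem}\label{lem:alpha}
The map $\Omega\bS_\infty(M)\to F(M)$ is a weak equivalence.
\end{lem}

\begin{proof}
We show that $\bS^c_\infty(M)$ is weakly contractible. Let $h_j\colon T_j\to M\times B$ be a small family over a finite complex $B$. For each $j$, triangulate $B$ so finely that $T_j$ has a trivialisation over each simplex in which $h_j$ varies by less than $1/j$.

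We construct bundle isomorphisms $T_j\to M\times B$ which agree with $h_j$ on the boundary and are at small distance from $h_j$. Over the vertices they exist by the $\alpha$-approximation theorem \cite{CF}. Suppose they are given over the boundary of a simplex. Comparing with the value at one vertex gives a map from a sphere to a small neighbourhood of the identity in $\Top(M)$. By local contractibility of $\Top(M)$ \cite{EK} this map has a small extension over the simplex. The induction has $\dim B$ steps, so the result is small.

Since $M$ is a compact ANR, $h_j$ is homotopic to this isomorphism by a small fibrewise homotopy rel boundary. This is a null-homotopy in $\bS^c_\infty(M)$.
\end{proof}

\section{The algebraic theory of surgery with control}\label{sec:algebra}

We use the $L$-spectra of \cite{Ra92}, whose simplices are ads of Poincar\'e complexes. See \cite[Section 5]{CM} for a review of the algebraic structure invariant.

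\subsection{The obstruction spectrum}

Let $G$ be a finite group. Define an additive category with involution $\sA(G)$ as follows. An object is a sequence of finitely generated based free $\Z G$-modules, with each basis element placed at a point of $M$. A morphism is a sequence of homomorphisms of small radius. Joining nearby points by short paths gives a functor from $\sA(G)$ to sequences of based free $\Z[\pi\times G]$-modules, which \emph{forgets control}.

Let $\bL^c(G)$ be the quadratic $L$-spectrum of the Poincar\'e complexes in $\sA(G)$ which are simple after forgetting control. Let $\bL^u(G)$ be the simple quadratic $L$-spectrum of the target category, so that $\pi_n\bL^u(G)$ consists of sequences in $L_n(\Z[\pi\times G])$. Define
\[
\bY(G)=\operatorname{hofib}\big(\bL^c(G)\to\bL^u(G)\big),\qquad \bY=\bY(1).
\]
These are module spectra over the symmetric $L$-spectrum $\bL^\bullet$ of $\Z$ \cite[Appendix B]{Ra92}. Multiplication by $t\in\pi_4\bL^\bullet$ is the periodicity isomorphism. We write $\bY^*(B)$ for unreduced cohomology.

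\subsection{The invariant of a family}

Let $X$ be a sequence of $e$-manifolds over $M$ equipped with $G$-coverings. Choose finite simplicial complexes $K_j$ of bounded dimension and maps $M\to K_j\to M$, such that simplices have small images and the composites are homotopic to the identity by small homotopies.

A point of $F(X)$ gives simple homotopy equivalences $V_j\to X_j\times I$. Make them transverse to the dual cells of $K_j$. The quadratic kernels of the pieces \cite[Example 9.14]{Ra92} form a quadratic Poincar\'e pair in $\sA(G)$. Its boundary is contractible in $\sA(G)$, because the structure over $1\in I$ is small. So we obtain an $(e+1)$-dimensional Poincar\'e complex in $\sA(G)$, which is simply contractible after forgetting control. Applying this to every simplex defines
\[
s\colon F(X)\longrightarrow\Omega^{\infty+e+1}\bY(G).
\]
For $G=1$ a map $f\colon B\to F(X)$ therefore has an invariant $s(f)\in\bY^{-e-1}(B)$.

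Kernels are additive and vanish on homeomorphisms. Hence $s$ is unchanged by (a), takes (b) to the sum, and takes (c) to the slant product with $[S^1]$. The construction uses only the blocks of a family. So for $X=M$ it is also defined on sequences of maps $B\to\Omega\wS(M)$, compatibly with Lemma \ref{lem:alpha}.

\begin{prop}\label{prop:detect}
Let $B$ be a finite complex. If two sequences of maps $B\to\Omega\wS(M)$ have the same invariant in $\bY^{-d-1}(B)$, then their $j$-th terms are homotopic for all large $j$.
\end{prop}

\begin{proof}
Let $\bL_\bullet$ be the periodic quadratic $L$-spectrum of $\Z$, and let $\mathbb S(M)$ be the homotopy fibre of the assembly map $M_+\wedge\bL_\bullet\to\bL(\Z\pi)$. Our invariant is the composite of Ranicki's map
\[
\Omega\wS(M)\longrightarrow\Omega^{\infty+d+1}\mathbb S(M)
\]
with the controlled assembly of Yamasaki \cite{Ya}, performed at finer and finer scales.

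Ranicki's map is a weak equivalence by \cite[Theorem 18.5]{Ra92}, applied to $M\times D^k$ for $k\geq1$. Here we may use the periodic spectrum, since it has the same homology on $M$ as its $1$-connective cover in degrees greater than $d$.

Pedersen, Quinn and Ranicki \cite[Sections 3--7]{PQR} prove the following. For every sufficiently small $\epsilon$, and $\delta$ sufficiently small in terms of $\epsilon$, controlled assembly is an isomorphism from $H_n(M;\bL_\bullet)$ to the group of $n$-dimensional quadratic Poincar\'e complexes of radius less than $\delta$, modulo cobordisms of radius less than $\epsilon$. Moreover small isomorphisms over $\Z$ are simple after forgetting control \cite[Section 8]{Qu}. So controlled assembly identifies $\pi_n\bL^c(1)$ with the group of sequences in $H_n(M;\bL_\bullet)$, for large $n$ and hence for all $n$ by periodicity.

By the five lemma and induction over the cells of $B$, it identifies $\bY^*(B)$ with the group of sequences in $\mathbb S(M)^*(B)$.
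\end{proof}

\subsection{Realisation}

\begin{prop}\label{prop:realise}
Let $Q$ be a sequence of smooth $e$-manifolds over $M$, $e\geq8$, with $G$-coverings $\wh Q$ such that $\wh Q\to M$ is finely $1$-connected. Then
\[
s\colon\pi_0F(Q)\longrightarrow\pi_{e+1}\bY(G)
\]
is onto. The elements coming from $\pi_{e+2}\bL^u(G)$ are realised by loops of smooth structures.
\end{prop}

\begin{proof}
For large $j$ we have $\pi_1(Q_j)\cong\pi\times G$. Let $w\in\pi_{e+1}\bY(G)$ have image $a\in\pi_{e+1}\bL^c(G)$. By algebraic surgery \cite{Ra89}, $a$ is represented by a non-singular quadratic form in $\sA(G)$ if $e=2n-1$, and by a non-singular formation if $e=2n$.

We realise $a$ by Wall's construction \cite[Theorems 5.8 and 6.5]{Wa}, as is done for $G=1$ in \cite[Section 2]{BFMW}. The hypothesis provides three things: each basis element can be moved a small distance to a point of $\wh Q$; points of $\wh Q$ with nearby images are joined by small paths; and small loops in $\wh Q$ bound small discs.

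If $e=2n-1$, take a small unknotted $(n-1)$-sphere for each basis element. Use finger moves along small paths to obtain regular homotopies with the prescribed intersections and self-intersections over $\Z G$. Attach $n$-handles to $Q\times I$ along the resulting spheres.

If $e=2n$, attach trivial $n$-handles to create the hyperbolic form of the formation. Represent a basis of the second lagrangian by tubing parallel copies of the standard spheres along small paths. The intersection points are paired by small Whitney circles which lift to loops in $\wh Q$. Remove them using small Whitney discs, which are disjoint by general position, and attach $(n+1)$-handles.

In both cases we obtain a normal cobordism $V$ with small handles and kernel $a$, from the identity to a map $h\colon Q'\to Q$. All the attaching spheres and belt spheres have codimension at least $3$, so $\wh Q'\to M$ is finely $1$-connected. Since $a$ is non-singular, the kernel of $h$ is contractible in $\sA(G)$. By the controlled Whitehead theorem \cite[Section 5]{Qu} the covering map $\wh h$ is a small homotopy equivalence. As $G$ acts freely, an inverse and the homotopies can be constructed one orbit of cells at a time, so $h$ is small too. It is simple because $a$ is.

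The image of $a$ in $\pi_{e+1}\bL^u(G)$ is zero. Hence $V$ is normally cobordant rel boundary to a simple homotopy equivalence $V'\to Q\times I$. By the $s$-cobordism theorem $V'$ is a product. So it defines a point $y\in F(Q)$, and $s(y)$ maps to $a$.

The difference $w-s(y)$ comes from a sequence in $L_{e+2}(\Z[\pi\times G])$. We remove it by ordinary Wall realisation on $V'$ rel boundary. If $w$ itself comes from $\pi_{e+2}\bL^u(G)$, only this last step and the $s$-cobordism theorem are needed, starting from $V'=Q\times I$. Both are valid in the smooth category.
\end{proof}

\section{Families over products of lens spaces}\label{sec:flat}

\subsection{The embeddings}

\begin{lem}\label{lem:thicken}
Let $X$ be a compact connected oriented manifold of dimension $n\geq8$, let $u\colon K\to X$ be a map from a finite connected $2$-complex and let $\delta>0$. Then there are a compact oriented smooth $4$-manifold $N$, a $\delta$-homotopy equivalence $v\colon N\to K$ and an embedding $N\times D^{n-4}\to\operatorname{int}X$ which is $\delta$-close to $u\circ v\circ\pr_N$. The embedding is smooth if $X$ is.

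In particular there is an embedding $N\times D^{n-4}\subset X$ such that $N\to X$ is $(\delta,1)$-connected and the discs $\{z\}\times D^{n-4}$ have diameter less than $\delta$.
\end{lem}

\begin{proof}
Choose a handle decomposition of $X$ with very small handles. By general position we may move $u$ slightly into the interior of the union $X_2$ of the handles of index at most $2$. The manifold $X_2$ is smoothable, since $\Top/\mathrm O$ is $2$-connected \cite{KS}.

Subdivide $K$ finely and thicken it to an oriented $4$-dimensional handlebody $N$ with one handle for each simplex. Choose the framings of the $2$-handles so that $w_2(N)=v^*u^*w_2(X_2)$. Approximate $u\circ v$ by an immersion which embeds a spine of $N$, and shrink $N$ towards the spine to obtain an embedding. Its normal bundle is oriented, has rank at least $4$ and has $w_2=0$. As $N$ has the homotopy type of a $2$-complex, this bundle is trivial. Take a thin tubular neighbourhood.

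For the last statement let $K$ be a spine of $X_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
We use induction on $r$, for all $N$ and $\delta$ simultaneously. For $r=0$ take $Q=U$ and $p=\pr_N$, and push $U$ slightly into its interior.

Let $r\geq1$. Write $U=N\times D^4\times D^{e-8}$ and let $S^3$ act on $D^4\subset\mathbb H$ by left multiplication. The action is free on $N\times A$, where
\[
A=\{z\in D^4 \mid \tfrac13\leq|z|\leq\tfrac23\}\times D^{e-8}.
\]
Note that $A$ is simply connected. Apply Lemma \ref{lem:thicken} to the $e$-manifold $X=N\times A/C$, with a very small $\delta'$. This gives
\[
U'=N'\times D^{e-4}\subset\operatorname{int}X,
\]
with thin discs and with $N'\to X$ a $(\delta',1)$-connected map. The preimage of $U'$ in $N\times A$ is $\wh N'\times D^{e-4}$, where $\wh N'\to N'$ is a $C$-covering.

The manifold $U'$ is again of the form considered in the proposition, and it has the same dimension. Apply the inductive hypothesis to it, with $G'=C^{r-1}$ and a still smaller $\delta''$. We obtain $\wh Q'\to Q'$, $p'\colon Q'\to N'$ and $\iota'_{g'}\colon\wh Q'\to U'$. Put
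\[
Q=Q',\qquad \wh Q=\wh Q'\times_{N'}\wh N',\qquad p\colon Q'\xrightarrow{p'}N'\subset X\longrightarrow N.
\]
Then $\wh Q\to Q$ is a covering with group $G'\times C=G$.

Since $\pr_{N'}\circ\iota'_{g'}$ is very close to $\wh p'$, the pull-backs of $\wh N'$ along these two maps are canonically identified. Hence $\iota'_{g'}$ lifts to a family of $C$-equivariant embeddings
\[
\kappa_{g'}\colon\wh Q\longrightarrow\wh N'\times D^{e-4}\subset N\times A,
\]
with $\kappa_{g'c'}=\kappa_{g'}\circ c'$ for $c'\in G'$. Using the action of $S^3$ on $N\times A$, define
\[
\iota_{(g',g)}(z)=g\cdot\kappa_{g'}(z),\qquad (g',g)\in(S^3)^{r-1}\times S^3 .
\]
For $(c',c)\in G$ we have
\[
\iota_{(g'c',gc)}(z)=gc\cdot\kappa_{g'}(c'z)=g\cdot\kappa_{g'}\big((c',c)z\big),
\]
which is (1). The map $\wh p$ is the composite
\[
\wh Q\longrightarrow\wh N'\longrightarrow N\times A\longrightarrow N.
\]
The first two maps are pulled back along coverings from a $(\delta'',1)$-connected map and a $(\delta',1)$-connected map. The third has the lifting property for $2$-complexes exactly, because $A$ is simply connected. This gives (2). Finally the action of $S^3$ preserves the $N$-coordinate and the discs of $U'$ are thin, which gives (3).
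\end{proof}

\subsection{The product formula}

Let $U_j=N_j\times D^{e-4}$ be a sequence whose control maps factor through finely $1$-connected maps $N_j\to M$. Apply Proposition \ref{prop:flat} to each $U_j$, with $\delta_j$ tending to $0$ fast enough. Then $\wh Q\to M$ is finely $1$-connected, and the embeddings $\iota_g$ preserve the control maps up to a small error. Put $\widetilde B=(S^3)^r$ and $B=\widetilde B/G$.

Let $h\colon Q'\to Q$ be a structure, with $G$-covering $\wh h$. For $g\in\widetilde B$, transport $\wh h$ into $U$ by $\iota_g$ and extend by the identity. By isotopy extension this is a fibre bundle of structures over $\widetilde B$, and by (1) it descends to $B$. So each $y\in F(Q)$ determines a map
\[
f_y\colon B\longrightarrow F(U).
\]

Let $E$ be a simple non-singular skew-hermitian form over $\Z C$, regarded as a $2$-dimensional symmetric Poincar\'e complex. The tensor product over $\Z$ gives a homomorphism
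\[
-\otimes E^{\otimes r}\colon\pi_n\bY\longrightarrow\pi_{n+2r}\bY(G).
\]
The underlying unimodular skew form over $\Z$ is $C$-invariant, so it defines a local system $\sE$ on $S^3/C$. The chain complexes of the simplices with coefficients in $\sE$ define a class $[\sE]\in(\bL^\bullet)^{-2}(S^3/C)$.

\begin{prop}\label{prop:product}
If $s(y)=z\otimes E^{\otimes r}$ with $z\in\pi_{e+1-2r}\bY$, then
\[
s(f_y)=z\cdot([\sE]\times\dots\times[\sE])\in\bY^{-e-1}(B).
\]
\end{prop}

\begin{proof}
Let $h\colon V\to Q\times I$ be the equivalence defined by $y$. Dissect it using the control map of $Q$, and let $D$ be its quadratic kernel in $\sA(G)$.

The family $f_y$ is a homeomorphism outside the embedded flat bundle. So its kernel is that of the flat family $\widetilde B\times_G\wh h$. By (3) we may use on this family the control map given by $\wh p$, which is $G$-invariant and independent of the parameter.

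Let $\tau$ be a simplex of $B$, with preimage $\widetilde\tau\subset\widetilde B$. The block over $\tau$ is $\widetilde\tau\times_G\wh h$. Apply the product formula \cite[Proposition 8.1]{Ra80} to the pieces of the dissection. It identifies the kernel of this block, compatibly with faces, with
\[
C_*(\widetilde\tau)\otimes_{\Z G}D,
\]
equipped with the product of the symmetric structure of $\widetilde\tau$ and the quadratic structure of $D$.

This algebraic construction can be applied to any Poincar\'e complex or cobordism over $\sA(G)$, and it commutes with forgetting control. So it defines a homomorphism $\pi_{e+1}\bY(G)\to\bY^{-e-1}(B)$ taking $s(y)$ to $s(f_y)$. We may therefore replace $D$ by $D_0\otimes E^{\otimes r}$, where $D_0$ together with its uncontrolled null-cobordism represents $z$. Then
\[
C_*(\widetilde\tau)\otimes_{\Z G}(D_0\otimes E^{\otimes r})\cong D_0\otimes C_*(\tau;\sE\boxtimes\dots\boxtimes\sE).
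\]
The right hand side represents the asserted product.
\end{proof}

\section{Moore spaces and the $G$-signature}\label{sec:moore}

From now on $m>1$ is a power of an odd prime, except in Lemma \ref{lem:div}, where it is arbitrary. Let $\chi$ be a faithful character of $C$. The image of the $C$-signature on $L_2(\Z C)$ contains $4(\chi-\bar\chi)$; see \cite[Theorem 13A.4]{Wa} and \cite{HT}. Let $E$ be the symmetrisation of a simple quadratic form with this $C$-signature.

\begin{prop}\label{prop:sign}
The restriction of $[\sE]$ to $P\subset S^3/C$ equals $q^*(bt)$ for some integer $b$ prime to $m$.
\end{prop}

\begin{proof}
We have $L^2(\Z)=L^3(\Z)=0$ and $L^4(\Z)=\Z t$. So $\Omega^{\infty+2}\bL^\bullet$ is simply connected with $\pi_2=\Z$, and maps from a $2$-complex into it are classified by a class $\sigma\in H^2(-;\Z)$. It suffices to show that $\sigma[\sE]$ generates $H^2(P;\Z)=H^2(C;\Z)=\Z/m$.

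For a local system of unimodular skew forms, let $W$ be the complex vector bundle obtained by choosing a compatible complex structure. On a closed oriented surface $\Sigma$, the number $\langle\sigma,[\Sigma]\rangle$ is the signature of $\Sigma$ with coefficients in the local system. By the theorem of Atiyah and Meyer \cite{At,Me} it equals $\pm4\langle c_1(W),[\Sigma]\rangle$, with a universal sign.

The group $\mathrm{Sp}_{2g}(\Z)$ is perfect for $g\geq3$, so its second integral cohomology is detected on surfaces. Hence $\sigma=\pm4c_1(W)$ for every local system of rank at least $6$. This includes $\sE$, whose rank is at least $2m$.

For $\sE$ the complex structure can be chosen $C$-invariant. Then $W$ is a representation of $C$, and by the definition of the $C$-signature $W-\overline W=\pm4(\chi-\bar\chi)$. Thus $2c_1(W)=\pm8c_1(\chi)$ and $\sigma[\sE]=\pm16c_1(\chi)$. This is a generator because $m$ is odd.
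\end{proof}

Let $q_r\colon P^{\times r}\to S^{2r}$ be the collapse onto the top cell. The next lemma passes from $P^{\times r}$ to a single Moore space.

\begin{lem}\label{lem:smash}
Let $F$ be a homotopy associative and homotopy commutative $H$-space and let $s\colon F\to Y$ be an $H$-map to an infinite loop space. Let $w\in\pi_{2r}Y$ with $r\geq1$. If there is a map $f\colon P^{\times r}\to F$ with $sf\simeq wq_r$, then there is a map $g\colon P_{2r}\to F$ with $sg\simeq wq$.
\end{lem}

\begin{proof}
Let $F_n$ be the component of $F$ containing $n\cdot f(*)$, and let $F_\infty$ be the telescope of the maps $F_n\to F_{n+1}$ which add $f(*)$. For finite connected pointed complexes $K$, the multiplication makes $[K,F_\infty]$ an abelian monoid. It is a group because $F_\infty$ is connected. Since $sf(*)$ lies in the identity component, $s$ induces a natural homomorphism $[K,F_\infty]\to[K,Y]$.

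Let $e_i$ be the self-map of $P^{\times r}$ which replaces the $i$-th coordinate by the base point, and put $\Pi=\prod_i(1-e_i^*)$. By the usual splitting for products, $[P^{\wedge r},F_\infty]$ maps isomorphically onto the image of the idempotent $\Pi$ on $[P^{\times r},F_\infty]$. The same holds for $Y$. Each $q_re_i$ is constant, so $\Pi(wq_r)=wq_r$. Therefore $\Pi f$ defines a map $f'\colon P^{\wedge r}\to F_\infty$ with $sf'\simeq w\circ q^{\wedge r}$.

Since $m$ is odd, for $i,i'\geq2$ there is a coproduct $P_{i+i'}\to P_i\wedge P_{i'}$ whose composite with $q\wedge q$ is homotopic to $q$ \cite[Section 6.2]{Ne}. Iterating gives a map $P_{2r}\to P^{\wedge r}$. Its composite with $f'$ factors through some $F_n$ by compactness, and this is $g$.
\end{proof}

\begin{lem}\label{lem:div}
Let $\Phi\to T\to Y$ be a fibration of pointed spaces and let $x\in\pi_kY$ with $k\geq3$. Then $xq\colon P_k\to Y$ has a pointed lift to $T$ if and only if $\del x\in\pi_{k-1}\Phi$ is divisible by $m$.
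\end{lem}

\begin{proof}
The map $xq$ is constant on $S^{k-1}\subset P_k$. So a lift over $S^{k-1}$ is an element $u\in\pi_{k-1}\Phi$. It extends over the top cell exactly when $mu=\del x$.
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The two statements are equivalent by Lemma \ref{lem:div}. An element divisible by two coprime integers is divisible by their product. So we may assume that $m$ is an odd prime power.

Put $(k,e)=(2r+1,d)$ if $k$ is odd, and $(k,e)=(2r,d-1)$ if $k$ is even. In both cases
\[
e\geq8\qquad\text{and}\qquad e+1+2r=d+k.
\]
Regard $x$ as a constant sequence in $\pi_{k-1}\Omega\wS(M)$ and let $w\in\pi_{d+k}\bY$ be its invariant. Let $b$ be as in Proposition \ref{prop:sign} and choose $b'$ with $bb'\equiv1$ modulo $m$. By periodicity there is an element $z\in\pi_{e+1-2r}\bY$ with $t^rz=(b')^rw$.

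By Lemma \ref{lem:thicken} there are embeddings $N_j\times D^{d-4}\subset M$ with small discs, such that $N_j\to M$ is finely $1$-connected. Let $U_j=N_j\times D^{e-4}$ and let $Q$ be as in Section \ref{sec:flat}. By Proposition \ref{prop:realise} there is a point $y\in F(Q)$ with $s(y)=z\otimes E^{\otimes r}$.

Let $f\colon P^{\times r}\to F(U)$ be the restriction of $f_y$. By Propositions \ref{prop:product} and \ref{prop:sign},
\begin{equation}\label{eq:main}
s(f)=q_r^*(b^rt^rz)=q_r^*\big((bb')^rw\big)=q_r^*w .
\end{equation}
The last equality holds because $q_r^*$ annihilates multiples of $m$. By stacking and Lemma \ref{lem:smash}, there is a map $g\colon P_{2r}\to F(U)$ with $s(g)=q^*w$.

We convert $g$ into a map $g'\colon P_{k-1}\to F(M)$ with $s(g')=q^*w$. If $k$ is odd, we extend by the identity. If $k$ is even, then $P_{2r}=S^1\wedge P_{k-1}$. We pull $g$ back to $S^1\times P_{k-1}$ and absorb the circle, which gives a map $P_{k-1}\to F(U\times S^1)$. We then extend by the identity along the embedding
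\[
U_j\times S^1=N_j\times D^{d-5}\times S^1\subset N_j\times D^{d-4}\subset M.
\]

By Lemma \ref{lem:alpha}, $g'$ comes from a sequence of maps $P_{k-1}\to\Omega\bS(M)$. By Proposition \ref{prop:detect}, for large $j$ the $j$-th of these becomes homotopic to $xq$ in $\Omega\wS(M)$. Multiplying by a constant loop makes it pointed without affecting this property. Its adjoint $P_k\to\bS(M)$ is the required lift.
\end{proof}

For odd $k$ the proof also applies when $d=8$.

For the remaining results we use the following theorem of Bustamante, Krannich and Kupers. Let $X$ be a compact smooth manifold of even dimension at least $6$ with finite fundamental group. Then $\pi_iB\Diff_\del(X)$ is finitely generated for $i\geq2$, and if $X$ is closed so is $\pi_iB\Top(X)$. This is \cite[Theorem A]{BKK} with its variants for manifolds with boundary and for homeomorphisms.

The higher homotopy groups of the space of homotopy automorphisms of such an $X$ rel boundary are finitely generated by obstruction theory. Hence the groups $\pi_i$, $i\geq2$, of the smooth structure space $\bS^{\Diff}(X)$ are finitely generated, as are those of $\bS(X)$ for closed $X$. The groups $\pi_i\wS(X)$ are finitely generated by the surgery exact sequence.

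\begin{proof}[Proof of Corollary \ref{cor:finite}]
The group containing $\del x$ lies in an exact sequence between $\pi_k\wS(M)$ and $\pi_{k-1}\bS(M)$, so it is finitely generated. By Theorem \ref{thm:main}, $\del x$ has $2$-power order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Apply Lemma \ref{lem:thicken} to a map from a presentation complex of $H$ which induces $\varphi$. We obtain a smooth embedding $X\times D^{d-8}\subset M$, where $X=N\times D^4$ has dimension $8$ and $\pi_1(X)=H$. The integer $k'=k+d-8$ is odd, say $k'=2r+1$. Let $x=\omega(a)\in\sS_\del(X\times D^{k'})$.

We claim that $2^ix$ lifts to $\pi_{k'}\bS^{\Diff}(X)$ for some $i$. For $r=0$ this follows from smooth Wall realisation and the $s$-cobordism theorem.

For $r\geq1$ we run the proof of Theorem \ref{thm:main} for $X$ and $x$. Now $w$ comes from $\bL^u(1)$, so $z\otimes E^{\otimes r}$ comes from $\bL^u(G)$. By Proposition \ref{prop:realise} we may take $y$ to be a loop of smooth structures. All the embeddings are smooth. So $f$, extended by the identity to $X$, takes values in $\Omega\bS_\infty^{\Diff}(X)$, and it satisfies \eqref{eq:main}. Apply Lemma \ref{lem:smash} to this loop space, and then Proposition \ref{prop:detect}. We find that $xq$ lifts to $\bS^{\Diff}(X)$ for every odd prime power $m$.

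Let $\Phi$ be the homotopy fibre of $\bS^{\Diff}(X)\to\wS(X)$. By Lemma \ref{lem:div} the obstruction to lifting $x$, which lies in $\pi_{k'-1}\Phi$, is divisible by every odd integer. This group is finitely generated, and the claim follows.

Represent the lift by a smooth family over $D^{k'}=D^{d-8}\times D^k$ which is trivial near the boundary. Regard it as a family of smooth structures on $X\times D^{d-8}$ over $D^k$, and extend by the identity to $M$. By naturality of Wall realisation the resulting bundle over $S^k$ represents $2^i\omega(\varphi_*a)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rho}]
(1) If a bundle over $S^k$ represents $x$, then the $\rho$-invariant of its total space is the invariant $\widetilde\rho_\del(x)$ of \cite{CM}. This is a homomorphism in $x$ \cite[Proposition 1.3]{CM}, and $\widetilde\rho_\del(\omega(a))$ is the $G$-signature of $a$ \cite{Pe}. The $G$-signature on $L_{2l}(\Z G)$ is rationally onto \cite[Chapter 13A]{Wa}. So the first statement follows from Theorem \ref{thm:smooth}.

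An element in the kernel of $\pi_k\bS(M)\to\pi_kB\Top(M)$ has total space $M\times S^k$, with its standard identification of fundamental groups. Its $\rho$-invariant is zero. Hence $\rho$ factors through the image in $\pi_kB\Top(M)$, which gives the bound on the rank.

(2) Let $H\subset\pi$ be a non-trivial finite cyclic subgroup. Choose $a\in L_{2l}(\Z H)$ whose $H$-signature is $n\neq0$ times the trivial representation. The $L^2$-signature and the ordinary signature of its image in $L_{2l}(\Z\pi)$ differ by $n/|H|-n\neq0$.

Let $\xi$ be a smooth bundle given by Theorem \ref{thm:smooth}. Chang and Weinberger \cite{ChW} show that the $L^2$-$\rho$-invariant is an invariant of oriented topological manifolds, and that Wall realisation changes it by this difference of signatures. So it is non-zero on the total space of every non-zero multiple of $\xi$, while it vanishes on $M\times S^k$. Hence $\xi$ has infinite order in $\pi_kB\Top(M)$.
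\end{proof}

\begin{thebibliography}{BFMW}
\small

\bibitem[At]{At} M.~F. Atiyah, \emph{The signature of fibre-bundles}, in Global Analysis, Univ. Tokyo Press, 1969, 73--84.

\bibitem[BFMW]{BFMW} J.~Bryant, S.~Ferry, W.~Mio and S.~Weinberger, \emph{Topology of homology manifolds}, Ann. of Math. 143 (1996), 435--467.

\bibitem[BL]{BL} D.~Burghelea and R.~Lashof, \emph{Geometric transfer and the homotopy type of the automorphism groups of a manifold}, Trans. Amer. Math. Soc. 269 (1982), 1--38.

\bibitem[BKK]{BKK} M.~Bustamante, M.~Krannich and A.~Kupers, \emph{Finiteness properties of automorphism spaces of manifolds with finite fundamental group}, arXiv:2103.13468.

\bibitem[CW]{CW} S.~Cappell and S.~Weinberger, \emph{A geometric interpretation of Siebenmann's periodicity phenomenon}, in Geometry and Topology (Athens, Ga., 1985), Dekker, 1987, 47--52.

\bibitem[ChW]{ChW} S.~Chang and S.~Weinberger, \emph{On invariants of Hirzebruch and Cheeger--Gromov}, Geom. Topol. 7 (2003), 311--319.

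\bibitem[CF]{CF} T.~A. Chapman and S.~Ferry, \emph{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. 101 (1979), 583--607.

\bibitem[CM]{CM} D.~Crowley and T.~Macko, \emph{The additivity of the $\rho$-invariant and periodicity in topological surgery}, Algebr. Geom. Topol. 11 (2011), 1915--1959.

\bibitem[EK]{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem[GRW]{GRW} S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, arXiv:2208.11507.

\bibitem[HT]{HT} I.~Hambleton and L.~R. Taylor, \emph{A guide to the calculation of the surgery obstruction groups for finite groups}, in Surveys on Surgery Theory, Vol.~1, Princeton, 2000, 225--274.

\bibitem[Ig]{Ig} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory 2 (1988), 1--355.

\bibitem[KS]{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton, 1977.

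\bibitem[KK]{KK} M.~Krannich and A.~Kupers, \emph{Pontryagin--Weiss classes and a rational decomposition of spaces of homeomorphisms}, arXiv:2504.20265.

\bibitem[Me]{Me} W.~Meyer, \emph{Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}, Bonn. Math. Schr. 53 (1972).

\bibitem[Ne]{Ne} J.~Neisendorfer, \emph{Algebraic methods in unstable homotopy theory}, Cambridge, 2010.

\bibitem[PQR]{PQR} E.~K. Pedersen, F.~Quinn and A.~Ranicki, \emph{Controlled surgery with trivial local fundamental groups}, in High-dimensional Manifold Topology, World Scientific, 2003; arXiv:math/0111269.

\bibitem[Pe]{Pe} T.~Petrie, \emph{The Atiyah--Singer invariant, the Wall groups $L_n(\pi,1)$, and the function $(te^x+1)/(te^x-1)$}, Ann. of Math. 92 (1970), 174--187.

\bibitem[Qu]{Qu} F.~Quinn, \emph{Ends of maps, I}, Ann. of Math. 110 (1979), 275--331.

\bibitem[Ra80]{Ra80} A.~Ranicki, \emph{The algebraic theory of surgery II}, Proc. London Math. Soc. 40 (1980), 193--283.

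\bibitem[Ra89]{Ra89} A.~Ranicki, \emph{Additive $L$-theory}, $K$-Theory 3 (1989), 163--195.

\bibitem[Ra92]{Ra92} A.~Ranicki, \emph{Algebraic $L$-theory and topological manifolds}, Cambridge, 1992.

\bibitem[Wa]{Wa} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem[We]{We} M.~Weiss, \emph{Dalian notes on rational Pontryagin classes}, arXiv:1507.00153.

\bibitem[WW1]{WW1} M.~Weiss and B.~Williams, \emph{Automorphisms of manifolds and algebraic $K$-theory: I}, $K$-Theory 1 (1988), 575--626.

\bibitem[WW2]{WW2} M.~Weiss and B.~Williams, \emph{Automorphisms of manifolds}, in Surveys on Surgery Theory, Vol.~2, Princeton, 2001, 165--220.

\bibitem[Ya]{Ya} M.~Yamasaki, \emph{$L$-groups of crystallographic groups}, Invent. Math. 88 (1987), 571--602.

\end{thebibliography}

\end{document}
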